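\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\SL}{\operatorname{\textsl{SL}}}\newcommand{\Th}{\textsl{Th}}
\newcommand{\ex}{\operatorname{e}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{\textsc{Penumbral Moonshine for a\\ Positive Proportion of Discriminants}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Penumbral moonshine provides optimal virtual modules at the discriminant $D_0=-3$ for eight lambencies, the first case being Thompson moonshine. We prove that all eight persist, with the same groups, levels, characters and leading coefficients, at every $D_0=-3u$ such that $u$ is an invertible square modulo an explicit integer. In particular, the Thompson group has optimal virtual modules for a positive proportion of all negative fundamental discriminants. One step of the proof also shows that the central $L$-value of a level one cuspidal eigenform of weight divisible by four is never zero.
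\end{abstract}

\section{Introduction}

We recall the results on which this work builds in \S\ref{sec:pen}, pose our main question in \S\ref{sec:mot}, and describe our answer in \S\ref{sec:res}.

\subsection{Penumbral Moonshine}\label{sec:pen}

Harvey and Rayhaun \cite{HR} observed that the coefficients of the weight $\frac12$ form
\[
2q^{-3}+248+2\cdot27000\,q^4-2\cdot85995\,q^5+\cdots
\]
are signed dimensions of representations of Thompson's sporadic group $\Th$. The graded module they predicted was shown to exist by Griffin and Mertens \cite{GM}. Duncan, Harvey and Rayhaun \cite{DHR} then placed it in a family, called penumbral moonshine, whose cases are indexed by a negative discriminant $D_0$ and a lambency $\ell$. Their main theorems produce virtual modules for $D_0=-3$ and $D_0=-4$. At $D_0=-3$ the McKay--Thompson series are optimal, in that they are determined up to theta series by a pole of discriminant $D_0$ at the infinite cusp.

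Two further kinds of $\Th$-module are known in half-integral weight. Khaqan \cite{Kh} has treated weight $\frac32$ with principal part $6q^{-5}$, and \cite{DHR2} gives a second module in weight $\frac12$, again with $D_0=-3$. In each of these works the discriminant is fixed.

\subsection{Motivation}\label{sec:mot}

It is asked in \S5 of \cite{DHR} how far the phenomenon extends beyond $D_0=-3$ and $D_0=-4$. Hecke operators lead from $-3$ to discriminants $-3f^2$, but never leave the field $\QQ(\sqrt{-3})$. Also, any congruence can be forced by multiplying all the series by a large integer, so the leading coefficient should be held fixed. This brings us to the following question.
\begin{quote}
{\sl Does Thompson moonshine, with its original levels, characters and leading coefficient, occur for other imaginary quadratic fields?}
\end{quote}
We know of no earlier example.

\subsection{Results}\label{sec:res}

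Our main result, Theorem \ref{thm:main}, gives a positive answer. For the Thompson group it states that there is an optimal virtual module with McKay--Thompson series $2q^{-3u}+O(1)$ whenever $u>0$ and
\begin{equation}\label{eqn:u}
u\equiv1\bmod 24,\qquad
\Big(\frac u5\Big)=\Big(\frac u7\Big)=\Big(\frac u{13}\Big)=\Big(\frac u{19}\Big)=\Big(\frac u{31}\Big)=1.
\end{equation}
Taking $u$ square-free we obtain a positive proportion of the negative fundamental discriminants, for example $D_0=-3\cdot6049$. The theorem extends the other seven cases of Theorem 4.1 of \cite{DHR} in the same way.

The proofs in \cite{GM,DHR} verify congruences by computer, for one discriminant at a time. We take the case $u=1$ as input and transfer it to all $u$ at once. By duality, a congruence that failed at $-3u$ would produce a form of weight $\frac32$ modulo $p$ whose coefficient at $3u$ is non-zero, although its coefficients at the exponents $3f^2$ vanish. We rule out such forms using a $p$-adic valence formula and a theorem of Nicolas and Serre \cite{NS}. All the computations can be done by hand.

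We give a guide to notation in \S\ref{sec:not} and prepare our tools in \S\ref{sec:pre}. The main theorem is proved in \S\ref{sec:mns}, which ends with the application to central values. We discuss what remains open in \S\ref{sec:sum}.

\section{Notation}\label{sec:not}

\begin{list}{}{\itemsep -1pt \labelwidth 14ex \leftmargin 15ex}
\item[$\gamma$] A matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in $\SL_2(\ZZ)$.
\item[$\ex(x)$, $q$] We set $\ex(x)=e^{2\pi ix}$ and $q=\ex(\tau)$.
\item[$e_r$] The standard basis vector indexed by $r\bmod 2m$.
\item[$\eta$, $\Delta$, $j$] The Dedekind eta function, its $24$th power, and the modular invariant.
\item[$\theta$, $\theta_{m,r}$] The series $\sum_k q^{k^2}$ and $\sum_{k\equiv r\,(2m)}q^{k^2/4m}\ex(kz)$.
\item[$n|h_v$] The character $\gamma\mapsto\ex(-vcd/nh)$ of $\Gamma_0(n)$, for $h$ dividing $\gcd(n,24)$.
\item[$\cJ$, $\cM$, $\Theta$] Spaces of forms. See \S\ref{sec:mod}.
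\item[{$H[\delta]$}] A coefficient of a Jacobi form $H$. See \S\ref{sec:mod}.
\item[$\sigma$, $\ord$] The $p$-adic size and order. See \S\ref{sec:val}.
\item[$\Phi$] An auxiliary form attached to $H$. See \S\ref{sec:fms}.
\end{list}

\section{Preliminaries}\label{sec:pre}

\subsection{Modular Forms}\label{sec:mod}

Fix an index $m$, a level $n$, and a character $\rho=n|h_v$. Let $\cJ$ be the space of weakly holomorphic Jacobi forms $H=\sum_rH_r\theta_{m,r}$ of weight $2$ and index $m$ such that $H|\gamma=\rho(\gamma)H$ on $\Gamma_0(n)$, and such that the $H_r$ vanish at every cusp other than $\infty$. We write $H[\delta]$ for the coefficient of $q^{\delta/4m}$ in $H_r$, where $r^2\equiv-\delta\bmod 4m$. This is only used when $r$ is unique up to sign. A term of a theta-coefficient, or of a scalar form, is called \emph{polar} if its exponent is at most $0$.

Let $\cM$ be the space of weakly holomorphic forms $F=(F_r)$ of weight $\frac12$, with multiplier system dual to that of $(H_r)$, that are bounded at every cusp other than $\infty$. This multiplier system is denoted $\varrho_m^{-1}\rho$ in \cite{DHR}. Write $F_r=\sum_DC(D,r)q^{D/4m}$. Let $\Theta\subset\cM$ be the finite-dimensional space of forms that are also bounded at $\infty$. For example, if $m=1$ and $\rho=3|3_2$ then $\Theta$ contains the form whose scalar version is $\theta(\tau)-3\theta(9\tau)$.

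These spaces are Galois stable, and are spanned by forms with rational coefficients and bounded denominators. By the residue theorem,
\begin{equation}\label{eqn:dual}
\text{the constant term of }\sum_rH_rF_r\text{ vanishes for }H\in\cJ\text{ and }F\in\cM.
\end{equation}
Serre duality gives the converse (see Theorem 3.1 of \cite{Bo}, applied to an induced representation). Prescribed terms with negative exponents, symmetric under $r\mapsto-r$, are realized by some $F\in\cM$ exactly when (\ref{eqn:dual}) holds against all cusp forms $H$. Prescribed symmetric polar terms are realized by some $H\in\cJ$ exactly when (\ref{eqn:dual}) holds against all $F\in\Theta$.

For a prime $l\nmid mn$ there is a Hecke operator on $\cM$ that replaces $C(D,r)$ with
\begin{equation}\label{eqn:hecke}
l\,C(l^2D,lr)+\Big(\frac Dl\Big)C(D,r)+C(D/l^2,r/l)
\end{equation}
(cf.\ \S4 of \cite{EZ}). It preserves $\rho$ because $l^2\equiv1\bmod h$.

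\subsection{Sizes and Orders}\label{sec:val}

Fix a prime $p$ and a valuation $v_p$ on $\overline\QQ$ with $v_p(p)=1$. The \emph{size} of $x\in\overline\QQ$ is $\sigma(x)=-v_p(x)$. Let $f\neq0$ be a weakly holomorphic form for a congruence subgroup, with algebraic coefficients. We let $\sigma(f)$ be the largest size of a coefficient, and let $\ord f$ be the least exponent of $q$ at which that size occurs. Both are additive on products. For a Jacobi form $f=\sum c(\nu,r)q^\nu\ex(rz)$ of index $M$ we define $\sigma(f)$ in the same way, and put
\[
\ord f=\int_0^1\min\{\nu-rx+Mx^2 : \sigma(c(\nu,r))=\sigma(f)\}\,dx .
\]
The integrand is a version modulo $p$ of the order function of \cite{GSZ}.

Suppose that a power of $f$ has level dividing $Np^e$, where $p\nmid N$. A \emph{branch} is a coset $\gamma\Gamma_0(p^e)$. It has \emph{depth} $i$ if $\gcd(c,p^e)=p^i$, and we call $\Gamma_0(p^e)$ itself the \emph{principal} branch. Branches index the components of the modular curve modulo $p$. The following facts about weakly holomorphic modular functions $f$ are standard consequences of Chapter 13 of \cite{KM} and the $q$-expansion principle.
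\begin{itemize}
\item[(R1)] The size $\sigma(f|\gamma)$ is constant on each branch.
\item[(R2)] If $f$ is invariant under $\Gamma_0(Np^e)$ and $\sigma(f)=0$, then its expansions on the principal branch reduce to those of a rational function on $X_0(N)$ over $\overline\FF_p$. This function is regular away from the cusps and supersingular points. If $\sigma(f|\gamma)\le0$ for all $\gamma$ then it is regular at the supersingular points too.
\end{itemize}

Put $t=(\eta(\tau)/\eta(p\tau))^{24/(p-1)}$. On a branch of depth $i$ the transformation law of $\Delta$ gives
\begin{equation}\label{eqn:t}
(\sigma,\ord)\big(t(p^k\tau)|\gamma\big)=
\begin{cases}(0,\,-p^k)&\text{if }i>k,\\ \big(-\frac{12}{p-1},\ p^{2i-k-1}\big)&\text{if }i\le k.\end{cases}
\end{equation}
We use formal products $E=\prod_{0\le k<e}t(p^k\tau)^{x_k}$ with $x_k\in\QQ$, and define their sizes and orders by additivity. The next lemma is a variant of Sturm's bound \cite{St}. The use of $E$ is modelled on Serre's trace argument \cite{Se}. Valence formulae at torsion points of Jacobi forms appear in work of Aoki and of Li--Wang (see \cite{LW}).

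\begin{lem}\label{lem:val}
Let $f$ be a scalar or Jacobi form of weight $k$ as above, and put $B=\max_\gamma\sigma(fE|\gamma)$. On any branch where $B$ is attained, the mean value of $\ord(fE|\gamma)$ is at most $k/12$.
\end{lem}

\begin{proof}
Suppose first that $f$ is scalar. After raising $fE$ to a power and dividing by a power of $\Delta$ we may assume that $E=1$ and $k=0$. After translating and scaling we may assume that $B=0$ is attained on the principal branch. By (R1), the product of the $f|\gamma$ over $\Gamma(Np^e)\backslash\Gamma_0(p^e)$ has size $0$ there, and it has size at most $0$ elsewhere. By (R2) it reduces to a non-zero polynomial in $j$, so its order is at most $0$.

If $f$ is a Jacobi form, specialize it at a torsion point of large prime order $P$, as in Theorem 1.3 of \cite{EZ}. The result is a scalar form of weight $k$, whose translates are specializations of the $f|\gamma$. After scaling, each $f|\gamma$ reduces to a non-zero theta function on a Tate curve, and this has finitely many zeros. So for large $P$ specialization preserves sizes. The order of a specialization is then at least the integrand defining $\ord(f|\gamma)$, evaluated at the corresponding $x\in\frac1P\ZZ/\ZZ$. Along a branch the torsion point is uniformly distributed over all points of order $P$, independently of $\gamma$ modulo $Np^e$. Now apply the scalar case and let $P\to\infty$.
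\end{proof}

Call a term of $f|\gamma$ \emph{negligible} if its size plus $\sigma(E|\gamma)$ is less than $B$. Call a branch \emph{excluded} if, after negligible terms are discarded, the exponents that remain force the mean order of $fE$ on it to exceed $k/12$. The lemma says that $B$ is not attained on an excluded branch.

If $f$ transforms under $\Gamma_0(Np^e)$ with a multiplier, its \emph{local order} at a cusp is its order times the width. The mean order on a branch is then the sum of the local orders at the cusps it meets, divided by the sum of their widths.

\subsection{Forms Modulo Two}

\begin{lem}\label{lem:NS}
Let $a\in\{1,3\}$, and let $\xi\in\overline\FF_2[\Delta]$ be supported on exponents congruent to $a$ modulo $8$. If the coefficient of $q^{af^2}$ in $\xi$ vanishes for all odd $f$ then $\xi=0$.
\end{lem}

\begin{proof}
Since $\Delta\equiv\sum_{f>0\text{ odd}}q^{f^2}$, the form $\xi$ is a combination of odd powers of $\Delta$. By Th\'eor\`eme 6.1 of \cite{NS}, the span of these powers has a basis dual to the functionals that extract the coefficient of $q$ from $T_3^iT_5^k\xi$, for $i,k\ge0$. Each such functional is a combination of coefficients of $\xi$ at exponents $3^{i'}5^{k'}$. An exponent of this shape that is congruent to $a$ modulo $8$ is $a$ times a square. So all the functionals vanish on $\xi$.
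\end{proof}

\section{Moonshine}\label{sec:mns}

We describe the groups in \S\ref{sec:gps}, construct the forms in \S\ref{sec:fms}, and prove that they arise from modules in \S\ref{sec:mds}.

\subsection{Groups}\label{sec:gps}

The lambencies at $D_0=-3$ are determined by their levels $m$. Their groups $G$ and leading coefficients $C_0$ are as follows.
\begin{center}
\begin{tabular}{c|ccccc}\toprule
$m$&$1$&$3$&$7$&$13$&$19,\ 21,\ 31,\ 39$\\\midrule
$G$&$\Th$&$3.G_2(3)$&$L_2(7)$&$\ZZ_3$&trivial\\
$C_0$&$2$&$4$&$2$&$1$&$1$\\\bottomrule
\end{tabular}
\end{center}
In \cite{DHR} each $g\in G$ receives a level $n_g$, a character $\rho_g$ and a matrix $M_g$. The level is the order of $g$, or of its image in $G_2(3)$ if $m=3$. If $m=3$ and $g$ is a non-trivial central element times an element of order prime to $3$, then $M_g=\operatorname{diag}(1,-\frac12,-\frac12,1,-\frac12,-\frac12)$. Otherwise $M_g=1$. For $\Th$ the non-trivial characters are the following.
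\begin{center}\small
\begin{tabular}{cccccccccc}\toprule
3A&3C&4B&6A&6B&8A&8B&9C&12AB&12D\\
$3|3_2$&$3|3_1$&$4|2_1$&$6|3_2$&$6|3_1$&$8|2_1$&$8|4_3$&$9|3_2$&$12|3_2$&$12|6_5$\\\midrule
15AB&18B&20A&21A&24AB&24CD&27ABC&30AB&39AB\\
$15|3_2$&$18|3_1$&$20|2_1$&$21|3_2$&$24|6_5$&$24|12_{11}$&$27|3_2$&$30|3_1$&$39|3_2$\\\bottomrule
\end{tabular}
\end{center}
For $m=3$ they are $3|3_2$ for 3F, $6|3_1$ for 6E, $8|2_1$ at level $8$, and $9|3_2$ at level $9$. For $m=7$ and $m=13$ the elements of order $3$ have $3|3_2$. In all other cases $h_g=1$. By inspection, if $s$ is the $p$-regular part of $g$, then $\rho_g(\gamma)=\rho_s(\gamma)$ whenever $c$ is divisible by $n_g$ and by the $p$-part of $n_gh_g$. Centralizer orders are taken from \cite{atlas}.

Write $\cJ_g$, $\cM_g$ and $\Theta_g$ for the spaces attached to $(m,n_g,\rho_g)$. Call $F\in\cM_g$ \emph{$D_0$-optimal} if $F_r=C_0q^{D_0/4m}+O(1)$ when $r^2\equiv D_0\bmod 4m$, and $F_r=O(1)$ for other $r$. Call a virtual graded $G$-module $W=\bigoplus_{r,D}W_{r,D/4m}$ \emph{$D_0$-optimal} if its traces are rational integers and, for each $g$, its McKay--Thompson series is $M_gF_g$ for some $D_0$-optimal $F_g\in\cM_g$. We impose no normalization on the theta series. The following result is our input.

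\begin{thm}[Theorem 4.1 of \cite{DHR}, and \cite{GM} for $m=1$]\label{thm:base}
For each of the eight values of $m$ there is a $(-3)$-optimal virtual $G$-module.
\end{thm}

(The multiplier of 12AB is singled out in \cite{GM}. With the character $12|3_2$ there is no exception, because the theta correction is a multiple of the even part of $\theta(\tau)-3\theta(9\tau)$.)

From now on $u$ denotes a positive integer that is congruent to the square of a unit modulo $24m\,\#G$. For $m=1$ this is condition (\ref{eqn:u}).

\subsection{Forms}\label{sec:fms}

Let $H\in\cJ_g$, and write $\rho_g=n|h_v$. We give three constructions of a form $\Phi$ that has $H[3u]$ among its coefficients, and for which we can bound orders from below.

\paragraph{Construction I.}
Suppose that $mn$ has no prime factor greater than $3$. Put $L=18/m$ and $\psi=\eta(\tau)^5/\eta(2\tau)^2$, and define
\begin{equation}\label{eqn:I}
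\Phi=\sum_{k\equiv1\,(24)}H[3k]q^{k/24}=\frac1L\sum_{i\bmod L}\ex(-\tfrac i{24})H_m\Big(\frac{\tau+i}L\Big).
\end{equation}
The eta quotient $\psi(L\tau)\theta_{m,m}(\tau,0)$ has weight $2$ and trivial character on $\Gamma_0(6L)$. So $H_m(\tau)/\psi(L\tau)$ is a modular function with character $\rho_g$ on $\Gamma_0(\operatorname{lcm}(n,6L))$, and $\phi=\Phi/\psi$ is its image under Atkin's operator $U_L$. By the level-lowering property of that operator, $\phi$ is a modular function for $\Gamma_0(6)$, or for $\Gamma_0(12)$ if $8\mid n$, with character
\begin{equation}\label{eqn:chr}
\gamma\mapsto\ex(-Lvcd/nh).
\end{equation}
This character has order $3$ if $27\mid mn$. Otherwise its order is the $2$-part of $h$. If we discard the polar terms and $H[3]$, $H[75]$, $H[147]$, then $\Phi$ has order at least $\frac{73}{24}$ at $\infty$.

\paragraph{Construction II.}
Suppose that $m=1$, and that $5\mid n$ or $n\in\{7,14,28\}$. Put $L=2$ and $\psi=\eta(2\tau)^6/\eta(\tau)^3$, and define
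\begin{equation}\label{eqn:II}
\Phi=\sum_{\delta\equiv3\,(8)}H[\delta]q^{\delta/8}=\frac12\sum_{i\bmod2}\ex(-\tfrac{3i}8)H_1\Big(\frac{\tau+i}2\Big).
\end{equation}
As before, $\phi=\Phi/\psi$ is a modular function with character (\ref{eqn:chr}), now for $\Gamma_0(10)$, $\Gamma_0(14)$ or $\Gamma_0(30)$. At the cusp $1/c$, of width $w$, the local order of $\psi$ is $3w/8$ for $c$ even and $0$ for $c$ odd. That of $\phi$ is congruent to $2vc^2w/nh$ modulo $1$.

At level $30$ we also apply Kohnen's projection at $5$ (cf.\ \cite{Ko}). Let $K$ be a sufficiently divisible integer prime to $5$. The translates of $\Phi(\tau/5)$ by $\Gamma(K)$ span a quotient of the representation of $\SL_2(\FF_5)$ induced from the quadratic character of a Borel subgroup. That representation is the sum of two irreducibles, on which a unipotent element has eigenvalues $1,\ex(\pm\frac15)$ and $1,\ex(\pm\frac25)$ respectively. Projecting to the appropriate one gives a form with the same transformation law, which we again call $\Phi$. At each cusp with $5\mid c$ the projection deletes the terms $q^x$ with $x\equiv\pm2$ modulo $5\ZZ_{(5)}$, and preserves those with $x\equiv\pm1$. Thus it deletes $x=\frac{11}8,\frac{19}8,\frac12$ and preserves $x=\frac{3u}8$. It has the shape $\frac12(1\pm5^{-1/2}\sum\gamma_i)$ with $\gamma_i\in\Gamma(K)$, so for $p\ne5$ it raises size bounds on a branch by at most $\sigma(\frac12)$.

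After discarding the polar terms and $H[3]$ we obtain the following lower bounds for the local orders of $\Phi$.
\begin{equation}\label{eqn:tabII}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l}
\text{level}&c&\text{local orders}\\\hline
10&10,\,2;\ \ 5,\,1&\frac{11}8,\,\frac78;\ \ \frac12,\,\frac12\\
14&14,\,2;\ \ 7,\,1&\frac{11}8,\,\frac58;\ \ 1,\,1\\
30&30,\,6,\,10,\,2;\ \ 15,\,3,\,5,\,1&\frac{27}8,\,\frac78,\,\frac{19}{24},\,\frac{23}{24};\ \ 2,\,1,\,\frac13,\,\frac23
\end{array}
\end{equation}

\paragraph{Construction III.}
Suppose that $mn$ has a prime factor $l\ge7$. If $l\mid m$ put $\Phi=H$. Otherwise let $\Phi$ be $\frac1l$ times the trace of $H(\tau/l,z)$ from $\Gamma_0(n/l)\cap\Gamma^0(l)$ to $\Gamma_0(n/l)$. This has index $ml$, and for $l\nmid r$ its coefficient at $(\nu,r)$ is the coefficient of $H$ at $(l\nu,r)$. In particular $H[3u]$ occurs, since $-3u$ is a non-zero square modulo $l$. For $p\neq l$ the trace does not raise bounds on the sizes of polar terms.

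The form $\Phi$ has index $M\in\{7,13,19,21,31,39\}$. It has level $1$, or level $3$ and character $3|3_2$ with $M\in\{7,13\}$, or level $2$, $4$ or $7$ with $M=7$. At the cusp $0$ of level $3$ we have $\nu\in\frac29+\frac13\ZZ$. Discard the polar terms, which are those with $4M\nu\le r^2$, and discard $H[3]$ at $\infty$. The next table lists the remaining pairs $(r,\nu)$ that minimize $\nu-rx$ for $0\le x\le\frac12$. The integrand defining $\ord$ is symmetric about $\frac12$, so these pairs give the stated lower bounds.
\begin{equation}\label{eqn:tabIII}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|l|c}
M&\text{cusp}&(r,\nu)&\ord\\\hline
7&\infty&(4,1),(7,2)&1/2\\
13&\infty&(6,1),(10,2)&1/3\\
19&\infty&(8,1),(12,2),(17,4)&17/60\\
21&\infty&(8,1),(12,2),(18,4)&1/3\\
31&\infty&(10,1),(15,2),(19,3),(22,4),(27,6)&1/4\\
39&\infty&(12,1),(17,2),(21,3),(30,6),(35,8)&1/4\\
7&0\text{ (level 3)}&(2,\frac29),(7,\frac{17}9)&1/6\\
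13&0\text{ (level 3)}&(3,\frac29),(5,\frac59),(12,\frac{26}9)&5/36\\
7&0\text{ (level 7)}&(1,\frac17),(3,\frac37),(5,1),(7,\frac{13}7)&5/42
\end{array}
\end{equation}
For $M=7$, discarding $H[12]$ as well replaces $(4,1)$ with $(3,1)$, and raises $\frac12$ to $\frac7{12}$. For $M=7$ and level dividing $4$, every non-polar term at every cusp has $28\nu-r^2\ge3$, which gives order at least $\frac3{28}$.

Unless we say otherwise, we use III whenever it applies, and use II only when $5\mid n$.

\begin{pro}\label{pro:tame}
Let $p\nmid n_g$, and in constructions I and II assume also that $p\nmid L$. Let $H\in\cJ_g$ have rational coefficients. If the polar terms of $H$ are $p$-integral, and so is $H[3f^2]$ for all $f$ prime to $mn_g$, then $\sigma(\Phi|\gamma)\le0$ for all $\gamma$. In particular, $H[3u]$ is $p$-integral.
\end{pro}

\begin{proof}
There is only one branch, and we take $E=1$. The construction introduces no denominators at $p$, so if $B>0$ then all the terms discarded above are negligible. We check that the branch is then excluded. For I we work on $\Gamma_0(12)$, and have $\frac{73}{24}>\frac{24}8$. For II we have $\frac{13}4>\frac{18}8$ at level $10$, and $10>\frac{72}8$ at level $30$. For III, the bounds at level $1$ exceed $\frac16$, and at levels $3$, $4$ and $7$ we have
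\[
\tfrac12+3\cdot\tfrac16>\tfrac13+3\cdot\tfrac5{36}>\tfrac46,\qquad
\tfrac12+5\cdot\tfrac3{28}>\tfrac66,\qquad
\tfrac7{12}+7\cdot\tfrac5{42}>\tfrac86 .
\]
Level $2$ is covered by level $4$. So $B\le0$ by Lemma \ref{lem:val}.
\end{proof}

\begin{cor}\label{cor:exist}
For each $g\in G$ there is a $(-3u)$-optimal form in $\cM_g$ with rational coefficients.
\end{cor}

\begin{proof}
By Theorem \ref{thm:base} and (\ref{eqn:hecke}) there is a $(-3f^2)$-optimal form for each $f$ prime to $mn_g$. So a rational cusp form $H\in\cJ_g$ has $H[3f^2]=0$, by (\ref{eqn:dual}). Applying Proposition \ref{pro:tame} at a large prime to all multiples of $H$ gives $H[3u]=0$. The claim now follows from duality.
\end{proof}

\subsection{Modules}\label{sec:mds}

We are ready for the main result.

\begin{thm}\label{thm:main}
Let $m\in\{1,3,7,13,19,21,31,39\}$, and let $G$ be the corresponding penumbral group. If $u$ is a positive integer that is congruent to the square of a unit modulo $24m\,\#G$, then there is a $(-3u)$-optimal virtual $G$-module.
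\end{thm}

The proof takes up the rest of this subsection.

\subsubsection*{Reduction to weight $\frac32$}

Let $g$ run over the rational conjugacy classes of $G$. Choose $F_g$ by Corollary \ref{cor:exist}, and put $\mathbf F=(M_gF_g)_g$ and $\mathbf\Theta=\bigoplus_gM_g\Theta_g$. Each coefficient of $\mathbf F$ is a rational class function. A \emph{test functional} is a finite sum of inner products of coefficients, having $D\ge0$, with virtual characters, that vanishes on $\mathbf\Theta$.

It suffices to show that $\lambda(\mathbf F)\in\ZZ$ for every test functional $\lambda$. Indeed, duality for lattices then shows, for each $X$, that some $\vartheta\in\mathbf\Theta$ makes the coefficients of $\mathbf F+\vartheta$ with $D\le X$ into integer-valued virtual characters. For large $X$ the set of such $\vartheta$ is a coset of a lattice in $\mathbf\Theta$. These lattices decrease with $X$, and they stabilize because denominators are bounded. So one $\vartheta$ works for all $X$.

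Write $\lambda=\sum_g\lambda_g$. The coefficients $\lambda_g(D,r)$ of $\lambda_g$ lie in $\frac1{\#C_G(g)}\ZZ$, and we let $\sigma(\lambda_g)$ be the largest of their sizes. Put $\kappa=2$ for $m\in\{3,7\}$, and $\kappa=1$ otherwise, so that $\kappa M_g$ is integral. Since $\lambda_g$ vanishes on $M_g\Theta_g$, there is a rational $H^g\in\cJ_g$ with polar part
\[
\kappa\sum_{D,r}\lambda_g(D,r)\,M_g(e_r+e_{-r})\,q^{-D/4m}.
\]
By (\ref{eqn:dual}) we have $\lambda_g(M_gF)=-H^g[|D_0|]$ for $D_0$-optimal $F$, both for $D_0=-3u$ and for $D_0=-3f^2$ with $f$ prime to $m$.

Now fix a prime $p$ and a $p$-regular rational class $s$. Let $S$ be the set of rational classes with $p$-regular part $s$, and put $H=\sum_{g\in S}H^g$. We must prove that
\begin{equation}\label{eqn:goal}
H[3u]\text{ is $p$-integral.}
\end{equation}
By Brauer's characterization of characters, the indicator function of $S$ is a $\ZZ_{(p)}$-combination of characters. So $\sum_{g\in S}\lambda_g$ is $p$-integral on virtual characters. This has two consequences.
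\begin{itemize}
\item[(P1)] For $f$ prime to $m$ and to the levels in $S$ we have $\sigma(H[3f^2])\le0$ and $\sigma(H^g[3f^2])\le\sigma(\lambda_g)$.
\item[(P2)] On a branch of depth $i$, the polar part of $H|\gamma$ is a combination of the $(e_r+e_{-r})q^{-D/4m}$ with coefficients of size at most
\[
b_i=\max\big(\{0\}\cup\{\sigma(\lambda_g): g\in S,\ p^{i+1}\mid n_gh_g\}\big).
\]
\end{itemize}
For (P1), apply Theorem \ref{thm:base} and the formula (\ref{eqn:hecke}), which is integral and independent of $g$. For (P2), the polar part vanishes unless $n_s\mid c$. In that case it is $\rho_s(\gamma)$ times the $p$-integral polar part of $H$, plus contributions from the classes that appear in $b_i$.

An exception arises for $p=m=3$, where $M_g$ varies on $S$. There we use the trivial bounds $b_0=b_1=v_3(\#C_G(s))$. On the principal branch the components with $3\mid r$ still have integral polar parts, and they are the only ones that enter (\ref{eqn:I}) there.

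Let $\Phi^g$ be obtained from $H^g$, by the same construction for all $g\in S$, and put $\Phi=\sum\Phi^g$.

\begin{lem}\label{lem:polar}
Suppose that $p\mid L$. The polar terms of the form (\ref{eqn:I}) or (\ref{eqn:II}) have size at most $\sigma(2)$ on the principal branch. At depth $0$ they have size at most
\[
\begin{cases}
\max(b_0-1,\ b_1)&\text{if }p=2,\\
\max(b_0-1,\ b_1+\frac12,\ b_2+2)&\text{if }p=3,\ m=1,\\
\max(b_0,\ b_1+1)&\text{if }p=m=3.
\end{cases}
\]
A single $\Phi^g$ has polar terms only where $n_g\mid Lc$, and on its principal branch they have size at most $\sigma(\lambda_g)$.
\end{lem}

\begin{proof}
Write $\left(\begin{smallmatrix}1&i\\0&L\end{smallmatrix}\right)\gamma=\gamma'\left(\begin{smallmatrix}A&*\\0&L/A\end{smallmatrix}\right)$, where $A=\gcd(a+ic,L)$ and $\gamma'$ has lower left entry $c'=Lc/A$. Up to a root of unity and a change of variable, the $i$th summand of $\Phi|\gamma$ is $L^{-1}A^{3/2}H_m|\gamma'$. The function $H_m|\gamma'$ is obtained from the theta-coefficients of $H|\gamma'$ by a row of a matrix of the Weil representation. This row is symmetric under $r\mapsto-r$, which contributes a factor $2$. Its entries have size at most $\frac12$ if $p\mid2m$ and $p\nmid c'$, and at most $0$ otherwise. Running through the possible $p$-parts of $A$, and using (P2), gives the bounds at depth $0$. When $c$ is highly divisible by $p$, the average over the $p$-part of $i$ merely extracts a subseries, so its denominator cancels. Finally, $H^g|\gamma'$ has no polar terms unless $n_g\mid c'$.
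\end{proof}

Except where we quote Proposition \ref{pro:tame} or argue directly, we suppose that (\ref{eqn:goal}) fails. Since $H[3u]$ is rational, we then have $\sigma(\Phi)\ge1$. So $B\ge1$ for every $E$, and on the principal branch the polar terms and the $H[3f^2]$ are negligible. The sizes and orders of $E$ quoted below come from (\ref{eqn:t}).

\subsubsection*{The primes $p\ge5$}

If $p\nmid\#C_G(s)$ then $S=\{s\}$, and Proposition \ref{pro:tame} applies.

Suppose next that $p\nmid m$, and that $p$ exactly divides $\#C_G(s)$. Then $S=\{s,g\}$ with $n_g=pn_s$, and $\rho_g$ is the restriction of $\rho_s$. Let $U$ be the operator that replaces $C(D,r)$ with $C(p^2D,pr)$. Up to a permutation of components it is the average of $F((\tau+i)/p^2)$ over $i\bmod p^2$, with each $i$ divisible by $4mn_sh_s$.

The form $UF_g$ has the same level and character as $F_g$, and is bounded at $\infty$ because $p\nmid3u$. The only other cusp at which it can have a pole is $1/n_s$. Sort the summands there by $\gcd(1+in_s,p^2)$. The one with gcd $p^2$ has no pole. Those with gcd $1$ contribute a Ramanujan sum modulo $p^2$ at $3u$, which vanishes. Those with gcd $p$ contribute $p^{-2}p^{1/2}$ times a quadratic Gauss sum. So the principal part of $pUF_g$ at this cusp is that of $F_s$ times a root of unity. Hence, for some root of unity $\varepsilon$,
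\[
F_g+\varepsilon pUF_g-F_s\in\Theta_g
\]
(cf.\ \cite{Ko}). The lattice argument above, applied to the single class $s$, shows with Proposition \ref{pro:tame} that $F_s$ can be chosen $p$-integral. The operator $1+\varepsilon pU$ preserves sizes, so it is bijective on $\Theta_g$, and we may choose $F_g$ with $F_g+\varepsilon pUF_g=F_s$. Then $F_g$ is $p$-integral and $F_g\equiv F_s\bmod p$. Since $\lambda_s+\lambda_g$ and $p\lambda_g$ are $p$-integral, (\ref{eqn:goal}) follows.

In the remaining cases $s=1$ and $(m,p)$ is $(1,5)$, $(1,7)$ or $(7,7)$. We apply Lemma \ref{lem:val} to $H$ itself, on $\Gamma_0(p)$. For $m=1$ take $E=t^{7/8}$. At depth $0$ the polar terms are negligible, because $3-\frac{21}8<1$ for $p=5$ and $2-\frac74<1$ for $p=7$. The other terms there have $4\nu-r^2\ge\frac1p$, so the mean order of $HE$ is at least $\frac1{4p}+\frac1{48}+\frac7{8p}>\frac16$. At $\infty$ the order is at least $\frac{13}{12}-\frac78>\frac16$. For $m=7$ take $E=t^{3/8}$. The polar terms are again negligible, and the two bounds are $\frac5{42}+\frac3{56}>\frac16$ and $\frac7{12}-\frac38>\frac16$. In each case both branches are excluded, which is a contradiction.

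\subsubsection*{The prime $3$}

\emph{(a)} If $3\nmid\#C_G(s)$ then Proposition \ref{pro:tame} applies. It also applies if $m=3$ and $n_s\in\{7,13\}$. For then $H\in\cJ_s$, and its polar part is $3$-integral because $M_g\equiv1\bmod3$ and $\sigma(\lambda_g)\le1$.

\emph{(b)} Suppose that $mn_s\in\{5,10,7,13\}$. Then $S=\{s,g\}$, and $\lambda_s$ and $\lambda_g$ have size at most $1$. If $5\mid n_s$, use construction II at level $30$ with $E=t^{1/4}$. By (\ref{eqn:tabII}) the mean order of $\Phi^gE$, after discarding, is at least $\frac{29}{72}-\frac14>\frac18$ on the principal branch, and at least $\frac{11}{216}+\frac1{12}>\frac18$ at depth $0$. Otherwise use construction III with $E=t^{1/8}$. By (\ref{eqn:tabIII}) the two bounds are at least $\frac13-\frac18>\frac16$ and $\frac5{36}+\frac1{24}>\frac16$.

If $B>1$ for $\Phi^g$ then both branches would be excluded, so $\Phi^gE$ has size at most $1$ everywhere. The same is true of $\Phi^sE$, by Proposition \ref{pro:tame} applied to $3H^s$. Hence $\Phi E$ attains its largest size on the principal branch. But that branch is excluded, by the same inequality as for $\Phi^g$.

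In the cases that remain we use construction I.

\emph{(c)} Suppose that $h_s>1$, so that $s$ is 4B, 8A or 8B in $\Th$, or has order $8$ in $3.G_2(3)$. Then $3$ exactly divides $\#C_G(s)$, and $\Phi$ transforms under $\Gamma_0(12)$ with a multiplier. Take $E=t^{3/8}$. At depth $0$ the polar terms have size at most $2$ by Lemma \ref{lem:polar}, while $E$ has size $-\frac94$ and order $\frac18$. So this branch is excluded. The principal branch has total width $6$, and is excluded because $\frac{73}{24}>6(\frac18+\frac38)$.

\emph{(d)} Finally suppose that $n_s\mid4$ and $h_s=1$. Let $\Phi'$ be the sum of the $\Phi^g$ with $27\mid mn_g$. These classes have centralizers of order $27$, and $\Phi'$ has no polar terms at depth $0$. So the inequalities in (c) give $\sigma(\Phi')\le3$. The function $\phi=\Phi/\psi$ is invariant under $\Gamma_0(18)$, and an element of $\Gamma_0(6)$ changes it by $(\omega-1)\Phi'/\psi$, where $\omega^3=1$. Thus $\Phi$ has size at most $\max(\sigma(\Phi),\frac52)$ at depth $1$.

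For $m=1$ we have $b_0\le10$, $b_1\le7$ and $b_2\le4$. For $m=3$ we have $b_0=b_1\le7$. So the polar terms at depth $0$ have size at most $9$. Take $E=t(\tau)^{9/8}t(3\tau)^{1/4}$. At depth $0$ it has size $-\frac{33}4$ and order greater than $\frac18$, so that branch is excluded. At depth $1$ it has size $-\frac32$. Hence $B$ is attained on the principal branch.

Scale $\phi$ to have size $0$. By (R2) it reduces to a non-zero function $\bar\phi$ on $X_0(2)$ over $\overline\FF_3$. It is regular at the cusps, because the polar terms of $\Phi$ are negligible and $\psi$ has local orders $\frac1{24}$ and $\frac13$. Put $x=\Delta(\tau)/\Delta(2\tau)$, so that $j\equiv(x+1)^3/x^2$. The only supersingular point is $x=-1$. We have $t(\tau)\equiv j$ and $t(3\tau)\equiv j^3$. Applying the last part of (R2) to a power of $\Phi E/\eta^3$, we see that the pole of $\bar\phi$ at $x=-1$ has order at most $3(\frac98+\frac34)<6$. So $\bar\phi$ is a polynomial of degree at most $5$ in $y=1/(x+1)$. Modulo $3$ we have $y-y^3\equiv\Delta(\tau)-\Delta(2\tau)$, and
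\begin{align*}
y&\equiv q-q^2+q^3+q^4-q^6-q^7-q^8+q^9+q^{12}+O(q^{13}),\\
q^{-1/24}\psi&\equiv1+q+q^2+q^5+q^7+q^{12}+O(q^{15}).
\end{align*}
By (P1), the coefficients of $q^{f^2/24}$ in $\psi\bar\phi$ vanish for $f$ prime to $6$. Taking $f=1,5,7$ shows that $y^3$ divides $\bar\phi$. For $f=11,17,19$ the coefficients of $\psi y^3$, $\psi y^4$ and $\psi y^5$ are
\[
(1,1,1),\qquad(0,2,0),\qquad(1,0,2),
\]
respectively. These vectors are independent modulo $3$, so $\bar\phi=0$. This is a contradiction.

\subsubsection*{The prime $2$}

\emph{(a)} If $\#C_G(s)$ is odd and construction III applies, then Proposition \ref{pro:tame} gives (\ref{eqn:goal}).

\emph{(b)} Suppose that $m=1$ and $s=1$. Put $\xi=\sum_{\delta\equiv3\,(8)}H[\delta]q^\delta$, so that $\sigma(\xi)\ge1$. The quotient $\xi/\theta^3$ is a weakly holomorphic modular function for some $\Gamma_0(2^e)$. Scale $\xi$ to have size $0$. The polar terms and the terms at $3f^2$ then reduce to $0$. Since $\theta\equiv1$, and the only supersingular point is $j=0$, (R2) shows that the reduction of $\xi$ is a polynomial in $1/j\equiv\Delta$. This contradicts Lemma \ref{lem:NS}.

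\emph{(c)} Suppose that $mn_s\in\{5,7,15\}$. We use construction II. If $m=7$ we apply it to the forms of index $1$ and level $7n_g$ whose theta-coefficients are $\frac12\sum_{r\equiv\mu\,(2)}H^g_r(7\tau)$, for $\mu=0,1$ (cf.\ \S5 of \cite{EZ}). Their sum satisfies the bounds (P2) for index $1$ at all cusps, because $\kappa=2$ and the sum over $r$ is symmetric.

If $mn_s\in\{5,7\}$ then $b_0\le3$ and $b_1\le2$. If $n_s=15$ then $b_0\le1$ and $b_1=0$, and the projection at $5$ adds at most $1$ to sizes. So in all cases the polar terms of $\Phi$ have size at most $0$ on the principal branch, and at most $2$ at depth $0$. Take $E=t^{1/10}$, which has size $-\frac65$ at depth $0$. By (\ref{eqn:tabII}) the mean order of $\Phi E$ is at least $\frac14-\frac1{10}>\frac18$ on the principal branch, and at least $\frac1{12}+\frac1{20}>\frac18$ at depth $0$. So both are excluded.

These are the only branches unless $n_s=5$, when the character of 20A creates a branch of depth $1$. The same two inequalities give $\sigma(\Phi^{\rm20A})\le2$. On the extra branch $\Phi$ has the size of $\Phi-2\Phi^{\rm20A}$, which is at most $\sigma(\Phi)$. So $B$ is still attained on an excluded branch.

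\emph{(d)} Finally suppose that $mn_s>1$ is a power of $3$. We use construction I. Let $\Phi'=\Phi^{\rm12D}$ if $m=1$ and 12D lies in $S$, and let $\Phi'=0$ otherwise. Let $\Phi''$ be the sum of the $\Phi^g$ with $8\mid n_g$. The rest of $\Phi$ transforms under $\Gamma_0(6)$ with a single multiplier. Each principal branch below has total width $4$.

The class 12D has centralizer order $24$, and $\Phi'$ has no polar terms at depth $0$. Take $E=t^{1/4}$, which has order $\frac18$ there. Since $\frac{73}{24}>4(\frac18+\frac14)$, both branches are excluded if $B>3$. So $\sigma(\Phi')\le3$.

The conjugacy classes that contribute to $\Phi''$ have centralizer order $24$, and share one McKay--Thompson series in Theorem \ref{thm:base}. They come in pairs with conjugate $2$-regular parts. A virtual character takes congruent values on such a pair, modulo the prime above $2$, so its sum over these classes is an even integer. Therefore the polar terms of $\Phi''$, and its coefficients at $3f^2$, have size at most $2$. There are no polar terms at depth $0$ or $1$. By (\ref{eqn:chr}), the local orders at the cusps $\frac16$ and $\frac12$ of depth $1$ are congruent to $\frac1{24}+\alpha$ and $\frac18-\alpha$, for some $\alpha\in\{\frac14,\frac12,\frac34\}$. So they sum to at least $\frac76$, and the mean order at depth $1$ is at least $\frac7{24}$.

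Take $E=t(\tau)^{5/24}t(2\tau)^{1/12}$, which has orders $\frac18$, $-\frac18$, $-\frac38$ at depths $0$, $1$, $2$. Since $\frac7{24}-\frac18>\frac18$ and $\frac{73}{24}>4(\frac18+\frac38)$, all branches for $\Phi''$ are excluded if $B>2$. So $\sigma(\Phi'')\le2$, and $\Phi''$ has size at most $3$ at depth $1$.

Now consider $\Phi$ on $\Gamma_0(48)$. Relative to the rest of $\Phi$, an element of $\Gamma_0(6)$ of depth $3$ multiplies $\Phi''$ by a sign, and one of depth $2$ multiplies it by a fourth root of unity. One of depth $1$ changes the sign of $\Phi'$, and replaces $\Phi''$ with a form of size at most $3$. So at depths $1$, $2$, $3$ the size of $\Phi$ is at most
\[
\max(\sigma(\Phi),3),\qquad\max(\sigma(\Phi),\tfrac32),\qquad\sigma(\Phi).
\]
Take $E=t(\tau)^{5/24}t(2\tau)^{1/8}t(4\tau)^{1/24}$, which has sizes $-\frac92$, $-2$, $-\frac12$, $0$ at depths $0$, $1$, $2$, $3$. Then $B$ is attained at depth $0$ or on the principal branch. We have $b_0\le6$ and $b_1\le5$, so the polar terms at depth $0$ have size at most $5$, and are negligible. The order of $E$ there is $\frac9{64}>\frac18$, so that branch is excluded. The principal branch is excluded because $\frac{73}{24}>4(\frac18+\frac58)$.

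This proves (\ref{eqn:goal}) in every case, and completes the proof of Theorem \ref{thm:main}.\hfill$\square$

\subsection{Central Values}

The argument in case (b) for the prime $2$ makes no use of the weight, and has a consequence that we have not found in the literature. For even $k$ the statement below was verified up to weight $500$ by Conrey and Farmer \cite{CF}, and was proved for a positive proportion of forms by Luo \cite{Lu}. The idea of reducing forms of half-integral weight modulo $2$ to obtain non-vanishing goes back to \cite{KZ,OS}.

\begin{thm}
Let $f$ be a cuspidal Hecke eigenform of weight $2k$ for $\SL_2(\ZZ)$. If $k$ is even then $L(f,k)\neq0$. If $k$ is odd then $L(f\otimes\chi_{-3},k)\ne0$.
\end{thm}

\begin{proof}
Put $a=1$ for $k$ even and $a=3$ for $k$ odd. Let $\sum c(n)q^n$ be the corresponding eigenform in the plus space of weight $k+\frac12$ and level $4$, with algebraic coefficients. Let $D$ be a fundamental discriminant with $(-1)^kD>0$. By \cite{KZ}, $c(|D|)$ vanishes exactly when $L(f\otimes\chi_D,k)$ does, and $c(|D|n^2)$ is a multiple of $c(|D|)$.

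These twists all have root number $1$. So by Theorem B of \cite{FH}, which allows a non-vanishing twist to be prescribed at finitely many places, we have $c(|D|)\ne0$ for some such $D$ with $|D|\equiv a\bmod8$. Thus $\xi=\sum_{n\equiv a\,(8)}c(n)q^n$ is a non-zero form of level $64$. Scale it to have $2$-adic size $0$. By (R2), applied to $\xi/\theta^{2k+1}$, its reduction lies in $\overline\FF_2[\Delta]$. By Lemma \ref{lem:NS} some $c(an^2)$ is non-zero, and hence $c(a)\ne0$.
\end{proof}

\section{Summary and Outlook}\label{sec:sum}

We have shown that penumbral moonshine at $D_0=-3$ extends to every discriminant that differs from $-3$ by the square of a unit at the primes dividing $6m\,\#G$.

Some hypothesis on $D_0$ is necessary. By \cite{Ko}, the plus space of weight $\frac32$ and level $76$ contains a non-zero cusp form. By (\ref{eqn:dual}), there is no $D_0$-optimal form for the class 19A of $\Th$ when the $|D_0|$th coefficient of that cusp form is non-zero. We do not claim that the conditions (\ref{eqn:u}) are the weakest possible.

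Three problems are left open here. Our modules are virtual, as in the main theorems of \cite{DHR}, and we have not established the positivity that \cite{GM} obtain for $u=1$. We have not treated the family at $D_0=-4$, whose McKay--Thompson series have poles at several cusps. Finally, our proof is not constructive. Theorem \ref{thm:main} suggests that an algebraic construction of the Thompson moonshine module should depend on the field $\QQ(\sqrt{-3})$ only through its completions.

\end{document}
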